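\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=magenta]{hyperref}
\usepackage{mathpazo}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}{Question}

\newcommand{\ksetcover}{\textnormal{\textsc{$k$-SetCover}}}
\newcommand{\kclique}{\textnormal{\textsc{$k$-Clique}}}
\newcommand{\wone}{\mathsf{W[1]}}
\newcommand{\wtwo}{\mathsf{W[2]}}
\newcommand{\fpt}{\mathsf{FPT}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Cl}{\mathsf{Cl}}
\newcommand{\bit}{\mathsf{bit}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{Approximating Parameterized $k$-SetCover within $o(\log N)$\\ is W[1]-hard}
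\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that \ksetcover{} is $\wone$-hard to approximate within $(\ln N)/g(k)$ for every computable, nondecreasing and unbounded function $g$, where $N$ is the number of sets plus the number of elements. The best earlier ratio was $\log N/\log\log N$, and the greedy algorithm achieves $1+\ln N$. We also obtain the optimal constant: under the Parameterized Inapproximability Hypothesis, no FPT algorithm achieves $(1-\varepsilon)\ln N$. Both reductions are deterministic, and for randomized search algorithms both hypotheses are necessary. Our main tool is a deterministic construction of constant-degree, polynomially unbalanced lossless expanders for sets of polylogarithmic size.
\end{abstract}

\section{Introduction}

An instance of \ksetcover{} consists of an integer $k$ and a bipartite graph between a family $S$ of sets and a universe $U$. The task is to find $k$ members of $S$ that together cover $U$. Write $N=|S|+|U|$. The greedy algorithm has approximation ratio $1+\ln|U|$ \cite{Joh74,Lov75}, and improving its leading constant is $\mathsf{NP}$-hard \cite{Fei98,DS14}.

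The hard instances behind that threshold have large optima. When $k$ is small we can afford an FPT algorithm, one that runs in time $f(k)N^{O(1)}$ for a computable $f$. The exact problem is $\wtwo$-complete \cite{DF95}, so the question becomes:
\begin{center}
\textit{Can an FPT algorithm approximate \ksetcover{} better than the greedy algorithm does?}
\end{center}

Chen and Lin \cite{CL19} excluded constant ratios under $\wone\ne\fpt$. Ratios depending only on $k$ were excluded under {\sf Gap-ETH} by Chalermsook et al.\ \cite{CCK17}. Karthik, Laekhanukit and Manurangsi \cite{KLM19} and Lin \cite{Lin19} reached $(\log N)^{1/\mathrm{poly}(k)}$ under $\wone\ne\fpt$. Lin, Ren, Sun and Wang \cite{LRSW23} showed that constant ratios are even $\wtwo$-hard, and asked whether any FPT algorithm has ratio $o(\log N)$.

The current record is due to Guruswami and Ren \cite{GR26}, to Lin and Zheng \cite{LZ26}, and, as both papers report, to Karthik. They independently proved $\wone$-hardness for ratios of order $\log N/\log\log N$, up to factors depending on $k$. Lin and Zheng ask whether $(\log N)/f(k)$ is $\wone$-hard for some computable $f$.

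\medskip\noindent\textbf{Barriers of previous approaches.}
To exclude covers of size $h$, the reductions of \cite{GR26,LZ26} hash the instance to a small alphabet and create one element for every hashed description of $h$ sets that contain no solution. A description takes at least $\log h$ bits per set. The universe therefore has size $2^{\Omega(h\log h)}$, which limits $h$ to $O(\log N/\log\log N)$. To pass this limit, a false cover must be refuted with a number of bits per set that depends only on $k$. To match the greedy algorithm, the average must drop to about $1/k$ nats per set.

\medskip\noindent\textbf{Our results.}
We overcome both barriers. Our main theorem answers the two questions above.

\begin{theorem}\label{thm:main}
For every computable, nondecreasing and unbounded $g:\mathbb N\to\mathbb N^+$, it is $\wone$-hard under deterministic FPT reductions to approximate \ksetcover{} within ratio $(\ln N)/g(k)$.
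\end{theorem}

Since we may assume $k\le N$, this excludes the ratio $(\ln N)/g(N)$ as well. That is the usual effective meaning of $o(\log N)$ in parameterized complexity. In particular it excludes polynomial-time algorithms with such a ratio on instances where $k$ is at most any given computable, nondecreasing, unbounded function of $N$. This strengthens Theorem~2 of \cite{LRSW23}, which has ratio $o(\log N/\log\log N)$ and polylogarithmic $k$.

The leading constant is governed by the Parameterized Inapproximability Hypothesis (PIH) \cite{LRSZ20}, which asserts that parameterized 2-CSP is hard to approximate within some constant.

\begin{theorem}\label{thm:tight}
For all $\delta,\varepsilon\in(0,1)$ there is a deterministic FPT reduction from $\delta$-gap 2-CSP to $((1-\varepsilon)\ln N)$-gap \ksetcover{}. Hence, assuming PIH, no FPT algorithm approximates \ksetcover{} within ratio $(1-\varepsilon)\ln N$.
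\end{theorem}

Each of the two theorems has a converse.

\begin{theorem}\label{thm:converse}
In the following statements, ``algorithm'' means randomized FPT algorithm.
\begin{enumerate}
\item[(a)] Let $g$ be as in Theorem~\ref{thm:main}. Then \ksetcover{} has an algorithm with ratio $(\ln N)/g(k)$ if and only if \kclique{} has an algorithm.
\item[(b)] The following are equivalent:
\begin{enumerate}
\item[(i)] for some $\varepsilon>0$, \ksetcover{} has an algorithm with ratio $(1-\varepsilon)\ln N$;
\item[(ii)] for every $\varepsilon>0$, \ksetcover{} has an algorithm with ratio $\varepsilon\ln N$;
\item[(iii)] for every $\delta>0$, there is an algorithm that, given a satisfiable 2-CSP, finds an assignment violating at most a $\delta$ fraction of the constraints.
\end{enumerate}
\end{enumerate}
\end{theorem}

Two stronger statements are not proved here, and Theorem~\ref{thm:converse} explains what they would entail.
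\begin{itemize}
\item \emph{Hardness under $\wtwo\ne\fpt$.} Under this weaker hypothesis we do not improve the constant ratio of \cite{LRSW23}. By part (a), $\wtwo$-hardness at the ratio of Theorem~\ref{thm:main} would turn a randomized FPT algorithm for $\wone$ into one for $\wtwo$.
\item \emph{The optimal constant under $\wone\ne\fpt$.} By part (b), hardness at any fixed multiple of $\ln N$ is equivalent to the randomized search form of PIH. To our knowledge, deriving PIH from $\wone\ne\fpt$ is open. It was derived from {\sf ETH} in \cite{GLRSW24}, but a refutation of {\sf ETH} has since been announced \cite{Ope26}. Nothing in this paper uses {\sf ETH}.
\end{itemize}

\subsection{Our Techniques}

We start from a projection game, whose solutions are vectors $x=(x_v)_{v\in V}$ over a large alphabet $[n]$.

\medskip\noindent\textbf{The threshold graph proofs.}
In \cite{Lin19,KL21,LRSW23}, each letter $x_v$ is encoded by a code $(C_1,\dots,C_m)$. For each $j$, a short vector $t=(C_j(x_v))_{v\in V}$ serves as a fingerprint of the whole solution. We use the same fingerprints. The difficulty is that a false cover may contain many letters compatible with one fingerprint, and all their combinations must be refuted. In their self-reduction, Lin and Zheng \cite{LZ26} use list-recoverable codes to bound a similar number of combinations.

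\medskip\noindent\textbf{Our reduction.}
We choose the code so that, among any $\log^2 n$ letters, each letter can be made the sole \emph{owner} of its symbol in most coordinates. Our sets are tuples $(j,t,v,y)$, which say that the $j$-th fingerprint is $t$ and that $x_v=y$. An element of the universe assigns ownership to the letters and ignores every tuple whose letter does not own $j$. A true solution always has a coordinate owned by all its letters, so it is never ignored altogether. In a false cover, each fingerprint is left with at most one letter per vertex, and one inconsistency test refutes it. The cost per set depends only on $k$.

Such codes are lossless expanders of constant degree and polynomial imbalance. They exist by the probabilistic method, but the explicit constructions we know have constant imbalance \cite{CRVW02} or growing degree \cite{GUV09}; see \cite{AK19}. We construct them for the small sets we need. Our maps are low-degree polynomials. Coefficient vectors that fail to expand lie in a few hypersurfaces, which we compute and avoid. This use of annihilating polynomials is borrowed from algebraic complexity \cite{Str74,KV21}.

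For Theorem~\ref{thm:tight} we apply Feige's maximum coverage test \cite{Fei98}, brought to the parameterized setting in \cite{CGK19}, separately under each fingerprint. Non-owners can no longer be ignored, since naming them costs too much. Instead, each set carries $r$ fingerprints, and we group the sets by a random one. Sets whose letter fails to own several of the $r$ coordinates occupy few of the possible places, so the test avoids them cheaply. Sets whose letter fails to own exactly one coordinate matter only with probability $1/r$, so we can afford to refute them with the first reduction.

\section{Preliminaries}

Logarithms are to base $2$ unless written $\ln$. We identify an element of $U$ with its \emph{clause}, the collection of sets covering it. Thus $X\subseteq S$ is a cover if it meets every clause, and $\OPT(\Gamma)$ is the least size of a cover of the instance $\Gamma$.

A ratio $\rho$ always means $\max\{1,\rho\}$. The \emph{$\rho$-gap} problem is to distinguish $\OPT(\Gamma)\le k$ from $\OPT(\Gamma)>\rho k$. An algorithm has ratio $\rho$ if it outputs a cover of size at most $\rho k$ whenever $\OPT(\Gamma)\le k$. Randomized algorithms must succeed with probability $2/3$.

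A \emph{2-CSP} has variables over an alphabet $\Sigma$ and at most one constraint on each pair of variables. Its parameter is the number of variables. In \emph{$\delta$-gap 2-CSP} we must distinguish satisfiable instances from those in which every assignment violates more than a $\delta$ fraction of the constraints.

A \emph{projection game} $\Pi$ consists of a left-regular bipartite graph on $V\,\dot\cup\,W$ without isolated vertices, and a map $\pi_{v,w}:[n]\to[n]$ for each edge. Its parameter is $k=|V|+|W|$, and we call the members of $[n]$ \emph{letters}. For $x\in[n]^V$ let
\[
\val(x)=\mathop{\E}_{w}\ \max_{a\in[n]}\ \Pr_{v}\big[\pi_{v,w}(x_v)=a\big],
\]
where $w$ is drawn proportionally to its degree and $v$ is a uniform neighbor of $w$. This is the fraction of edges satisfied by $x$ and the best labeling of $W$. For nonempty $Y\subseteq[n]$ put $\val_Y(\Pi)=\max_{x\in Y^V}\val(x)$, and let $\val(\Pi)=\val_{[n]}(\Pi)$.

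We say that $n$ is \emph{large} if it exceeds a suitable computable function of the parameter and the fixed constants. An FPT reduction can make $n$ large by repeating letters.

Every 2-CSP gives a \emph{base game}. Here $V$ is the set of constraints, and $W$ is the set of variables occurring in them. The letters of a constraint list its satisfying pairs, with repetition, and $\pi_{v,w}$ returns the value of $w$. (An instance with an unsatisfiable constraint is rejected at once.) The base game has value $1$ exactly when the 2-CSP is satisfiable. A labeling satisfying a $1-\delta/2$ fraction of its edges violates at most a $\delta$ fraction of the constraints.

\begin{lemma}\label{lem:game}
For all $\delta,\eta\in(0,1)$ there is a polynomial-time map from 2-CSPs $\Phi$ with $k_0$ variables to projection games $\Pi$, whose parameter is bounded by a computable function of $k_0$, such that:
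\begin{itemize}
\item if $\Phi$ is satisfiable, then $\val(\Pi)=1$;
\item given $Y$ with $\val_Y(\Pi)>\eta$, we can find an assignment violating at most a $\delta$ fraction of the constraints of $\Phi$ in time $(2|Y|)^{O(k_0^2)}|\Phi|^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Rao \cite{Rao11} proved that the $R$-fold parallel repetition of a projection game of value at most $1-\beta$ has value at most $e^{-c\beta^2R}$, for an absolute constant $c>0$. Choose $R$ with $e^{-c\delta^2R/4}\le\eta$, and let $\Pi$ be the $R$-fold repetition of the base game. The first item is clear.

For the second, let $Y_0$ consist of the at most $R|Y|$ base letters that occur as coordinates of members of $Y$. Restrict the left alphabet of the base game to $Y_0$. The repetition of this game has value above $\eta$, so the game itself has value above $1-\delta/2$. We find its best labeling by exhaustive search.
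\end{proof}

\begin{lemma}[Universal sets \cite{NSS95}]\label{lem:universal}
For $2\le\ell\le\nu$ there is a subset of $\{0,1\}^\nu$ of size at most $2^\ell\ell^{O(\log\ell)}\log\nu$ in which every pattern appears on every $\ell$ coordinates. It can be constructed in time polynomial in $\nu$ and this bound.
\end{lemma}

Our hypotheses are the following.

\begin{hypothesis}[$\wone\ne\fpt$]
\kclique{} has no FPT algorithm.
\end{hypothesis}

\begin{hypothesis}[PIH]
For some $\delta>0$, the $\delta$-gap 2-CSP problem has no FPT algorithm.
\end{hypothesis}

\section{Ownership Codes}

This section constructs the combinatorial object used by both reductions.

\begin{definition}
Maps $C_1,\dots,C_m:[n]\to[q]$ form an \emph{$(h,\delta)$-ownership code} if, for every $Y\subseteq[n]$ with $|Y|\le h$, there are sets $O(y)\subseteq[m]$, $y\in Y$, such that
\begin{itemize}
\item $|O(y)|\ge(1-\delta)m$ for every $y\in Y$;
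\item $C_j(y)\ne C_j(y')$ whenever $y\ne y'$ and $j\in O(y)\cap O(y')$.
\end{itemize}
We say that $y$ \emph{owns} the coordinates in $O(y)$.
\end{definition}

\begin{theorem}\label{thm:code}
Let $K,D$ be positive integers and $m=(56KD)^7$. For all $n$ above a computable function of $K$ and $D$, a $(\log^2n,1/D)$-ownership code with $m$ maps and $q^K\le n$ can be constructed deterministically in time $n^{O(1)}$, with an absolute constant in the exponent.
\end{theorem}

We first show how to avoid the images of a few polynomial maps.

\begin{lemma}\label{lem:avoid}
Let $M\ge2$ and $d\ge1$, and let $\Psi_1,\dots,\Psi_T:\F^{M-1}\to\F^M$ be polynomial maps of degree at most $d$ over a finite field. Put $\Delta=T(Md)^M$. If $|\F|\ge\Delta$, then a point outside all their images can be found in time $(\Delta^M\log|\F|)^{O(1)}$.
\end{lemma}
\begin{proof}
Let $e=(Md)^M$. There are $e^M$ monomials in $M$ variables with all individual degrees below $e$. Composed with $\Psi_i$, they become polynomials in $M-1$ variables of degree below $Mde$. These lie in a space of dimension at most $(Mde)^{M-1}<e^M$. Gaussian elimination therefore finds a nonzero polynomial $H_i$, with individual degrees below $e$, that vanishes on the image of $\Psi_i$.

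The product $\prod_iH_i$ is nonzero and has individual degrees below $\Delta$. For any $A\subseteq\F$ of size $\Delta$, it is nonzero somewhere on $A^M$. We search this grid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Set
\[
K_0=8K,\qquad m_0=7K_0D,\qquad s=\lfloor(\log n)^{1/3}\rfloor,\qquad b=\lceil(\log n)/K_0\rceil .
\]
Let $\F$ be the field of order $2^b$ and $\F'$ its extension of degree $K_0$. Both can be built by exhaustive search. Fix an $\F$-basis of $\F'$, let $\lambda:\F'\to\F$ be the first coordinate, and regard $[n]$ as a subset of $\F'$.

\medskip\noindent\emph{Step 1: expansion for sets of size $s$.}
Consider maps $P_j(y)=\lambda(p_j(y))$ for $j\in[m_0]$, where $p_j\in\F'[Y]$ has degree below $s$. The coefficients of all the $p_j$ form a vector $c\in\F^M$ with $M=m_0K_0s$. Each $P_j(y)$ is a linear form in $c$, whose coefficients are polynomials of degree below $s$ in the $K_0$ coordinates of $y$. We look for $c$ such that
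\begin{equation}\label{eq:expand}
\sum_{j\in[m_0]}|P_j(Y)|\ge(m_0-K_0)|Y|\qquad\text{for all }Y\subseteq\F'\text{ with }|Y|\le s .
\end{equation}

Suppose \eqref{eq:expand} fails for $Y=\{y_1,\dots,y_\sigma\}$. For each $j$, take a spanning forest on $[\sigma]$ of the equivalence relation $P_j(y_a)=P_j(y_{a'})$. Together these forests have at least $e=K_0\sigma+1$ edges. Keep exactly $e$ of them. They give a linear system $A(y)c=0$ with $e$ rows, where $y\in\F^{K_0\sigma}$ lists the coordinates of the points.

By interpolation, the map $c\mapsto(P_j(y_a))_{j,a}$ is onto $\F^{m_0\sigma}$. The equations of forests are linearly independent on that space, so $A(y)$ has rank $e$. Choose a set $I$ of $e$ columns with $\det A_I(y)\ne0$, let $\bar I$ be its complement, and put $z=c_{\bar I}/\det A_I(y)$. Then
\[
(c_I,\,c_{\bar I})=\big(-\operatorname{adj}(A_I(y))\,A_{\bar I}(y)\,z,\ \ \det(A_I(y))\,z\big).
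\]
The right side is a polynomial map in $K_0\sigma+(M-e)=M-1$ variables, of degree at most $d=(K_0s+1)s$. It depends only on $\sigma$, the chosen edges and $I$. So every $c$ violating \eqref{eq:expand} lies in the image of one of at most $T=s(m_0s^2)^{K_0s+1}2^M$ maps that we can list.

With constants depending on $K$ and $D$, we have $\log\Delta=O(s\log s)$ and $M\log\Delta=O(s^2\log s)=o(\log n)$. For large $n$, Lemma~\ref{lem:avoid} thus finds in time $n^{O(1)}$ a vector $c$ satisfying \eqref{eq:expand}.

Now let $|Y|\le s$, and join each $y\in Y$ to the $m_0$ pairs $(j,P_j(y))$. Inequality \eqref{eq:expand} holds for all subsets of $Y$. By Hall's theorem we can give each $y$ exactly $m_0-K_0$ of its neighbors, with no neighbor given twice. Hence the $P_j$ form an $(s,K_0/m_0)$-ownership code.

\medskip\noindent\emph{Step 2: larger sets.}
For $J=(j_1,\dots,j_i)\in[m_0]^i$ let $P_J(y)=(P_{j_1}(y),\dots,P_{j_i}(y))$. Our code is $(P_J)_{J\in[m_0]^7}$. It has $m$ maps, and for large $n$ its alphabet size $q=2^{7b}$ satisfies $q^K\le2^{7K}n^{7/8}\le n$.

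Let $|Y|\le\log^2n\le s^7$. For $i=0,\dots,7$ we construct sets $O_i(y)\subseteq[m_0]^i$ of size $(m_0-K_0)^i$ such that every class
\[
\{y\in Y:\ J\in O_i(y),\ P_J(y)=u\}
\]
has at most $s^{7-i}$ members. The case $i=0$ is trivial. Given $O_i$, split each class into at most $s^{6-i}$ parts of size at most $s$, and apply Step 1 to each part. Put $(J,j)$ into $O_{i+1}(y)$ if $J\in O_i(y)$ and $y$ owns $j$ within its part for $J$. A new class lies inside an old class and contains at most one member of each of its parts, as required.

For $i=7$ all classes have at most one member, and $|O_7(y)|/m\ge1-7K_0/m_0=1-1/D$.
\end{proof}

\section{Proof of the Main Theorem}

We first describe a family of clauses in which a false cover is refuted by fixing only a few variables. The lemma is used again in Section~\ref{sec:tight}.

\begin{lemma}\label{lem:test}
Let $\Pi$ be a projection game with parameter $k$ and large $n$. Put $m=(56k^2)^7$, $B=m|V|$ and $Q_0=2^m$. In time $n^{O(1)}$ we can construct a set $\mathcal L$ of at most $Bn^2$ \emph{labels}, each with a \emph{position} in $[B]$ and a letter in $[n]$, and a set $\mathcal K_0$ of at most $3mn^2$ \emph{keys}. Each $\xi\in[Q_0]^{\mathcal K_0}$ determines, in time $n^{O(1)}$, a clause $\Cl(\xi)\subseteq\mathcal L$, and the following hold.
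\begin{itemize}
\item (Completeness) If $\val(x)=1$, there is a set $X_x\subseteq\mathcal L$, with exactly one label in each position, that meets every $\Cl(\xi)$.
\item (Soundness) Let $X\subseteq\mathcal L$ with $|X|\le\log^2n$. Suppose all letters of $X$ lie in a set $Y$ with $\val_Y(\Pi)<1$. Then we can fix $\xi$ on at most $4|X|$ keys so that $\Cl(\xi)\cap X=\emptyset$, whatever its other values are.
\end{itemize}
\end{lemma}
\begin{proof}
Take the code of Theorem~\ref{thm:code} with $K=D=k$, so that $q^{|V|}\le n$. Let
\[
\mathcal L=\{(j,t,v,y):\ j\in[m],\ t\in[q]^V,\ v\in V,\ y\in[n],\ C_j(y)=t_v\}.
\]
The label $(j,t,v,y)$ has position $(j,v)$ and letter $y$. Through fixed surjections from $[Q_0]$, the string $\xi$ specifies the following data, one item per key.
\begin{itemize}
\item For each $y\in[n]$, a set $O(y)\subseteq[m]$ of size at least $(1-1/k)m$.
\item For each $(j,t)$, a triple $(w,v_0,v_1)$, where $w\in W$ and $v_0,v_1$ are neighbors of $w$.
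\item For each $(j,t)$ and $a\in[n]$, a value $\bit(j,t,a)\in\{0,1\}$.
\end{itemize}
Let $(w,v_0,v_1)$ be the triple of $(j,t)$. The label $(j,t,v,y)$ belongs to $\Cl(\xi)$ if $j\in O(y)$ and, for some $\beta\in\{0,1\}$,
\[
v=v_\beta\qquad\text{and}\qquad\bit(j,t,\pi_{v,w}(y))=\beta .
\]

For completeness, let $X_x$ contain the label $(j,(C_j(x_u))_{u\in V},v,x_v)$ for each $j$ and $v$. Fix $\xi$. Since $|V|<k$, some $j$ lies in $O(x_v)$ for all $v$. Let $t=(C_j(x_u))_{u\in V}$, and let $(w,v_0,v_1)$ be the triple of $(j,t)$. As $\val(x)=1$, the letters $x_{v_0}$ and $x_{v_1}$ project to the same $a$ at $w$. With $\beta=\bit(j,t,a)$, the label $(j,t,v_\beta,x_{v_\beta})$ lies in $X_x\cap\Cl(\xi)$.

For soundness, apply the ownership property to the letters of $X$ and fix their sets $O(y)$ accordingly. Consider a pair $(j,t)$ occurring in $X$. For each $v$, at most one label $(j,t,v,y)\in X$ has $j\in O(y)$, because all such labels have $C_j(y)=t_v$. Let $x_v$ be its letter, or any member of $Y$ if there is no such label. Since $\val(x)<1$, there is a triple $(w,v_0,v_1)$ with
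\[
a_0:=\pi_{v_0,w}(x_{v_0})\ \ne\ a_1:=\pi_{v_1,w}(x_{v_1}).
\]
Assign this triple to $(j,t)$, and set $\bit(j,t,a_0)=1$ and $\bit(j,t,a_1)=0$.

A label $(j,t,v,y)\in X\cap\Cl(\xi)$ would have $y=x_v$, $v=v_\beta$ and $\bit(j,t,a_\beta)=\beta$ for some $\beta$, which is impossible. We fixed one key per letter and three keys per pair $(j,t)$, hence at most $4|X|$ keys.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $\Pi$, $m$ and $B$ be as in Lemma~\ref{lem:test}, and let $1\le h\le\log^2n$ be an integer. There is a deterministic reduction that outputs a set cover instance $\Gamma$ with $|S|\le Bn^2$ and $|U|\le2^{4mh}(4mh)^{O(\log(4mh))}\log n$ such that:
\begin{itemize}
\item (Completeness) If $\val(\Pi)=1$, then $\OPT(\Gamma)\le B$.
\item (Soundness) If $\val(\Pi)<1$, then $\OPT(\Gamma)>h$.
\item The reduction runs in time $2^{O(mh)}n^{O(1)}$.
\end{itemize}
\end{theorem}
\begin{proof}
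Let $S=\mathcal L$. Encode $\xi$ with $m$ bits per key, and take the clauses $\Cl(\xi)$ for all $\xi$ in a universal set from Lemma~\ref{lem:universal} with $\ell=4mh$. Completeness is that of Lemma~\ref{lem:test}. If $\val(\Pi)<1$ and $|X|\le h$, the universal set contains a string with the at most $4h$ values prescribed by Lemma~\ref{lem:test}. Its clause misses $X$.
\end{proof}

\begin{theorem}[Restated version of Theorem~\ref{thm:main}]
For every computable, nondecreasing and unbounded $g$, there is a deterministic FPT reduction from \kclique{} to $((\ln N)/g(k))$-gap \ksetcover{}.
\end{theorem}
\begin{proof}
Write the clique instance as a 2-CSP with one variable per clique vertex and adjacency constraints on all pairs. Let $\Pi$ be its base game, with $m$ and $B$ as above. Compute an integer $a$ with $g(aB)\ge7mB$, and make $n$ large, in particular at least $a$.

Apply Theorem~\ref{thm:reduction} with $h=\lfloor(\log n)/m\rfloor\ge B$. Output the disjoint union of $a$ copies of the result, with parameter $k'=aB$. Each copy has at most $n^3$ sets and $n^5$ elements, so $N\le n^7$ and the reduction is FPT.

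If the graph has a clique, the optimum is at most $k'$. Otherwise it is at least $a(h+1)$. This number exceeds $k'$, and
\[
a(h+1)>\frac{a\log n}{m}\ge k'\cdot\frac{\ln N}{7mB}\ge k'\cdot\frac{\ln N}{g(k')} .\qedhere
\]
\end{proof}

\section{The Optimal Constant}\label{sec:tight}

We will define a random clause and then select a small family of its outcomes. The selection uses the following notion.

Let $\mathcal K$ be the set of strings of length at most $d$ over $[n]$, and let $\zeta\in[Q]^{\mathcal K}$ be uniform. A \emph{tree event on $H$ keys} is an event $\bigcap_{\kappa\in T}\mathcal E_\kappa$, where $T\subseteq\mathcal K$ is closed under prefixes, $|T|\le H$, and $\mathcal E_\kappa$ depends only on the values of $\zeta$ at prefixes of $\kappa$, including $\kappa$ itself.

\begin{lemma}\label{lem:hitting}
Fix $d$. Given $n,Q,H\ge2$ and $p\in(0,1]$, we can deterministically construct a subset of $[Q]^{\mathcal K}$ that meets every tree event on $H$ keys of probability at least $p$. Its size is at most $p^{-1}(QH\log n)^{O(\sqrt H)}$, and the time is polynomial in $n$ and this bound.
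\end{lemma}

The proof is in Appendix~\ref{app:hitting}. The exponent $1$ on $p^{-1}$ is what preserves the leading constant.

\begin{theorem}\label{thm:tightreduction}
For every $\varepsilon\in(0,1)$ there are $\eta\in(0,1)$ and a deterministic reduction that maps a projection game $\Pi$, with parameter $k$ and large $n$, to a set cover instance $\Gamma$ and an integer $k'$ such that:
\begin{itemize}
\item (Completeness) If $\val(\Pi)=1$, then $\OPT(\Gamma)\le k'$.
\item (Soundness) From any cover of size at most $\max\{1,(1-\varepsilon)\ln N\}\cdot k'$ we can read off a set $Y\subseteq[n]$ with $|Y|\le2\log^2n$ and $\val_Y(\Pi)>\eta$.
\item The reduction runs in time $n^{O_\varepsilon(1)}$, and $k'$ is bounded by a computable function of $k$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose an integer $A\ge5$ and a number $\gamma\le1/2$, with $1/\gamma$ a positive integer, such that
\[
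\alpha^*:=\frac{(1+\gamma)^2}{(1-\gamma)^3}\qquad\text{satisfies}\qquad(1-\varepsilon)(A+1)\le\frac{A}{\alpha^*}.
\]
Let $\eta=\gamma^2$. Take $\mathcal L,\mathcal K_0,B,Q_0$ and $\Cl$ from Lemma~\ref{lem:test}, and choose integers
\[
\Lambda\ge B\big(\ln(B/\gamma)+4\ln Q_0\big),\qquad r=\Lambda/\gamma,
\]
depending only on $B$, $Q_0$ and $\gamma$. From now on, $C_1,\dots,C_m$ denotes a second code, given by Theorem~\ref{thm:code} with $K=kr$ and $D=r/\gamma$.

\medskip\noindent\textbf{The sets.}
A \emph{stem} is a tuple $\sigma=(J,\tau,v,y)$, where
\[
J=(j_1,\dots,j_r)\in[m]^r,\qquad\tau=(t_1,\dots,t_r)\in([q]^V)^r,\qquad v\in V,\qquad y\in[n],
\]
and $C_{j_i}(y)=(t_i)_v$ for all $i\in[r]$. Let $S$ consist of all pairs $(\sigma,b)$ of a stem and a label $b\in\mathcal L$. There are at most $q^{kr}\le n$ choices of $\tau$, so $|S|\le m^rkBn^4\le n^5$. Put $k'=m^r|V|B$.

\medskip\noindent\textbf{A random clause.}
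Fix $(i,j)\in[r]\times[m]$. We use a forest with four levels. All nodes make independent random choices, and the choice of an inner node \emph{selects} some of its children.
\begin{enumerate}
\item A root is a vector $t\in[q]^V$. It chooses $w\in W$ proportionally to its degree, and selects the children $(t,w,a)$ for all $a\in[n]$.
\item The node $(t,w,a)$ chooses a uniform neighbor $v$ of $w$. It selects the children $(t,w,a,v,y)$ with $\pi_{v,w}(y)=a$ and $C_j(y)=t_v$.
\item The node $(t,w,a,v,y)$ chooses a uniform $J\in[m]^r$ with $j_i=j$. It selects the children $(t,w,a,v,y,J,\tau)$ for which $t_i=t$ and $(J,\tau,v,y)$ is a stem. These children are the leaves.
\item A leaf draws a uniform $\xi\in[Q_0]^{\mathcal K_0}$. With probability $\gamma/B$ it is in \emph{full mode} and \emph{offers} the labels of $\Cl(\xi)$. Otherwise it offers all labels in one uniformly random position.
\end{enumerate}
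A node is \emph{reached} if it is a root or is selected by a reached parent. The clause consists of all $(\sigma,b)$ such that a reached leaf with stem $\sigma$ offers $b$.

\medskip\noindent\textbf{Completeness.}
Suppose $\val(x)=1$. For each $J$ and $v$, take the stem with $y=x_v$ and $t_{i'}=(C_{j_{i'}}(x_u))_{u\in V}$ for all $i'\in[r]$. Pair it with each of the $B$ labels in $X_x$. This gives $k'$ sets, and we show that they meet every possible clause.

Start at the root $t=(C_j(x_u))_{u\in V}$. When it chooses $w$, move to the common projection $a$ of $x$ at $w$. When $v$ is chosen, move to $y=x_v$. When $J$ is chosen, move to our stem for $(J,v)$. This leaf is reached, and in either mode it offers a label of $X_x$.

\medskip\noindent\textbf{Soundness for a random clause.}
Let $X\subseteq S$ be nonempty with $|X|\le\log^2n$. Let $Y$ be the set of letters occurring in its stems and labels, so $|Y|\le2|X|$. Suppose that $\val_Y(\Pi)\le\gamma^2$. We show that, for some $(i,j)$, the random clause misses $X$ with probability at least $e^{-\alpha^*|X|/k'}$.

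Apply the ownership property of the second code to the letters in the stems of $X$, obtaining sets $O(y)$. For a stem $\sigma$ let $X_\sigma=\{b:(\sigma,b)\in X\}$. If $X_\sigma\ne\emptyset$, fix a partial assignment $\xi_\sigma$ to at most $4|X_\sigma|$ keys, as in the soundness part of Lemma~\ref{lem:test}. These choices do not depend on $(i,j)$.

Now fix $(i,j)$. A node is \emph{empty} if $X_\sigma=\emptyset$ for all leaves at or below it. An empty leaf is always \emph{safe}. A nonempty leaf is safe if it offers a position containing no label of $X_\sigma$, or if it is in full mode and its string extends $\xi_\sigma$. An inner node is safe if all children it selects are safe. If all roots are safe, the clause misses $X$. Let $Z(\nu)$ be the probability that the node $\nu$ is safe.

Call a nonempty leaf with stem $(J,\tau,v,y)$ \emph{rare} if $j_i\notin O(y)$ and $j_{i'}\in O(y)$ for all $i'\ne i$. For a leaf $\nu$ with stem $\sigma$, put $\mu(\nu)=|X_\sigma|/B$. Put $\rho(\nu)=\mu(\nu)$ if $\nu$ is rare, and $\rho(\nu)=0$ otherwise. For an inner node, define $\mu$ and $\rho$ as the expected sums over the selected children. By independence, $Z$ of an inner node is the expected product of $Z$ over the selected children.

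A nonempty leaf has $\mu\ge1/B$, and $X_\sigma$ occupies at most a $\mu$ fraction of the positions. Its two ways of being safe give
\begin{equation}\label{eq:leaf}
1-Z\le\mu+\gamma/B\le(1+\gamma)\mu,\qquad\qquad Z\ge(\gamma/B)\,Q_0^{-4B\mu}\ge e^{-\Lambda\mu}.
\end{equation}
By the union bound and induction, $1-Z\le(1+\gamma)\mu$ holds at every node.

Call a node \emph{$\alpha$-good} if $Z\ge e^{-\alpha(\mu+\Lambda\rho)}$. Empty nodes are $\alpha$-good for every $\alpha$. By \eqref{eq:leaf}, rare leaves are $\alpha$-good for every $\alpha\ge1$.

\begin{claim}\label{clm:avg}
Let $\alpha\ge1+\gamma$. Suppose that, with probability at least $1-\gamma$, all children selected by an inner node $\nu$ are $\alpha$-good. Then $\nu$ is $\alpha/(1-\gamma)$-good.
\end{claim}
\begin{proof}
For a choice of $\nu$, let $z$ be the product of $Z$, and let $c$ be the sum of $\alpha(\mu+\Lambda\rho)$, over the selected children. If they are all $\alpha$-good, put $u=0$ and $c'=c$. Otherwise put $u=\min\{1,c\}$ and $c'=0$. In both cases $z\ge(1-u)e^{-c'}$; in the second case this is the union bound. Also $u+c'\le c$ and $\bar u:=\E u\le\gamma$.

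Apply Jensen's inequality to the distribution reweighted by $(1-u)/(1-\bar u)$, and use $\ln(1-\bar u)\ge-\bar u/(1-\bar u)$. This gives
\[
Z(\nu)=\E z\ge(1-\bar u)\exp\Big(-\frac{\E c'}{1-\bar u}\Big)\ge\exp\Big(-\frac{\bar u+\E c'}{1-\bar u}\Big)\ge\exp\Big(-\frac{\E c}{1-\gamma}\Big).
\]
Finally, $\E c=\alpha(\mu(\nu)+\Lambda\rho(\nu))$.
\end{proof}

We apply the claim at each of the three inner levels.
\begin{itemize}
\item Let $(t,w,a,v,y)$ be nonempty with $j\notin O(y)$. With probability at least $1-r/D=1-\gamma$, all coordinates of $J$ other than the $i$-th lie in $O(y)$. Then every selected leaf is rare or empty. So this node is $(1+\gamma)/(1-\gamma)$-good.
\item Fix a root $t$. For each $v$, at most one stem letter $y$ of $X$ has $j\in O(y)$ and $C_j(y)=t_v$. Call it $x_v$, taking any member of $Y$ if there is none. Call $w$ \emph{scattered} if $\Pr_v[\pi_{v,w}(x_v)=a]\le\gamma$ for every $a$.

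Let $w$ be scattered. With probability at least $1-\gamma$, the node $(t,w,a)$ chooses a $v$ with $\pi_{v,w}(x_v)\ne a$. Then each nonempty selected child has $y\ne x_v$, and hence $j\notin O(y)$. So $(t,w,a)$ is $(1+\gamma)/(1-\gamma)^2$-good for every $a$.
\item Since $\val(x)\le\gamma^2$, Markov's inequality shows that $t$ chooses a scattered $w$ with probability at least $1-\gamma$. So every root is $(1+\gamma)/(1-\gamma)^3$-good.
\end{itemize}

It remains to choose $(i,j)$. Consider a stem $(J,\tau,v,y)$. If $j_i\ne j$, no leaf has this stem. If $j_i=j$, it has one leaf for each neighbor $w$ of $v$. By left-regularity, the probabilities of reaching these leaves sum to $1/(|V|m^{r-1})$. Moreover, its leaves are rare for at most one value of $i$. For uniform $(i,j)$ we therefore have
\[
\E\sum_t\mu(t)=\frac{|X|}{k'},\qquad\qquad\E\sum_t\rho(t)\le\frac{|X|}{rk'} .
\]
As $\Lambda/r=\gamma$, some $(i,j)$ has $\sum_t(\mu(t)+\Lambda\rho(t))\le(1+\gamma)|X|/k'$. The roots are safe independently, so for this pair
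\begin{equation}\label{eq:safe}
\Pr[\text{all roots are safe}]\ge e^{-\alpha^*|X|/k'} .
\end{equation}

\medskip\noindent\textbf{The universe.}
Write the nodes as strings whose successive symbols are $t$, $(w,a)$, $(v,y)$ and $(J,\tau)$. Give each leaf one further child for each key in $\mathcal K_0$, holding that entry of its string $\xi$. All these strings have length at most $5$ over an alphabet of size $n^3$. The choice at each of them can be generated exactly by one uniform variable in $[Q]$, where $Q$ is bounded in terms of $k$ and $\varepsilon$.

The event in \eqref{eq:safe} is the intersection of the following conditions over all nonempty leaves.
\begin{itemize}
\item If the leaf is reached and offers a position, then that position contains no label of $X_\sigma$.
\item For each key fixed by $\xi_\sigma$: if the leaf is reached and is in full mode, then that key has its prescribed value.
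\end{itemize}
Each condition depends on the variables along one path. Each stem belongs to at most $k$ leaves, so this is a tree event on $9k|X|$ keys.

For each $(i,j)$, apply Lemma~\ref{lem:hitting} with $H=\lceil(\log n)^{3/2}\rceil$ and $p=n^{-A}$. Let $U$ consist of the clauses of all resulting outcomes. Then $|U|\le rm\cdot n^{A+o(1)}$, so $N\le n^{A+1}$ for large $n$. The running time is $n^{O(A)}$.

Finally, let $X$ be a cover of the size allowed in the statement. For large $n$, the choice of $A$ gives $|X|\le k'A(\ln n)/\alpha^*$, and so $9k|X|\le H\le\log^2n$. If $\val_Y(\Pi)\le\gamma^2$, then the event in \eqref{eq:safe} has probability at least $n^{-A}$. One of our outcomes lies in this event, and its clause misses $X$. This is a contradiction, so $\val_Y(\Pi)>\eta$.
\end{proof}

\begin{theorem}[Restated version of Theorem~\ref{thm:tight}, with a search form]\label{thm:search}
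For all $\delta,\varepsilon\in(0,1)$ there is a deterministic FPT reduction from $\delta$-gap 2-CSP to $((1-\varepsilon)\ln N)$-gap \ksetcover{}. Moreover, any cover of the output instance within this ratio can be converted in FPT time into an assignment violating at most a $\delta$ fraction of the constraints.
\end{theorem}
\begin{proof}
Take $\eta$ from Theorem~\ref{thm:tightreduction}. Apply Lemma~\ref{lem:game}, make $n$ large, and apply Theorem~\ref{thm:tightreduction}. A satisfiable instance yields a cover of size at most $k'$.

Conversely, a cover within the ratio yields a set $Y$ with $|Y|\le2\log^2n$ and $\val_Y(\Pi)>\eta$. Lemma~\ref{lem:game} then finds the required assignment. Its running time is FPT, because $(\log n)^c\le f(c)\,n$ for a computable $f$. In particular, no such cover exists for a no-instance.
\end{proof}

\section{Conclusion}

Under $\wone\ne\fpt$, FPT time cannot improve the greedy ratio for \ksetcover{} by an effectively unbounded factor. Under PIH it cannot improve the leading constant either. By Theorem~\ref{thm:converse}, the remaining issue at this scale is, up to randomization and search, the following one.

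\begin{question}
Does $\wone\ne\fpt$ imply PIH?
\end{question}

The $\wtwo$-hardness of super-constant ratios, raised in \cite{LRSW23}, also remains open. Lin and Zheng \cite{LZ26} relate it to the $\wtwo$-hardness of the exact problem with a subpolynomial universe. Theorem~\ref{thm:converse}(a) shows that $\wone$ suffices for ratio $(\ln N)/g(k)$, which suggests a question from the other side.

\begin{question}
For which ratios does approximating \ksetcover{} reduce to \kclique{}? Does the ratio $(\log N)^{0.99}$?
\end{question}

\appendix

\section{Hitting Tree Events}\label{app:hitting}

The proof follows the hash-and-split method of \cite{NSS95}, with pairwise independent sampling \cite{CG89} inside the blocks.

\begin{proof}[Proof of Lemma~\ref{lem:hitting}]
Fix a tree event of probability at least $p$ with key set $T$, and let $\ell=\lceil\sqrt H\rceil$. We describe an assignment in the event by a list of choices, and then enumerate all such lists.

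\medskip\noindent\emph{Hashing.}
At most $H$ symbols occur in $T$, and the product of their pairwise differences is less than $n^{H^2}$. So one of the first $\lceil H^2\log n\rceil+1$ primes, say $L$, keeps them distinct modulo $L$. Here $L\le(H\log n)^{O(1)}$.

Reducing symbols modulo $L$ embeds $T$, with its prefix order, in the set $\mathcal K_L$ of strings of length at most $d$ over $\mathbb Z_L$. Assignments on $\mathcal K_L$ pull back to $\mathcal K$, so we may work in $\mathcal K_L$. Order it lexicographically, so that the extensions of any string form an interval.

\medskip\noindent\emph{Splitting.}
Call $\kappa\in T$ \emph{heavy} if it is a prefix of more than $\ell$ members of $T$. There are at most $\ell$ heavy keys of each length, and prefixes of heavy keys are heavy. Fix the values at the heavy keys so that the event keeps conditional probability at least $p$.

The other keys of $T$ form subtrees of size at most $\ell$, rooted at the minimal non-heavy keys. Each remaining condition $\mathcal E_\kappa$ now depends on a single subtree. Scan the subtrees in order, closing a block as soon as it has at least $\ell$ keys. Adding empty blocks if needed, we obtain $\ell+1$ blocks of at most $2\ell$ keys each. They lie in the respective parts of a partition of $\mathcal K_L$ into $\ell+1$ possibly empty intervals.

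The conditioned event is an intersection of independent events $\mathcal F_0,\dots,\mathcal F_\ell$, one for each block. Their probabilities satisfy $\prod_ip_i\ge p$ and $p_i\ge Q^{-2\ell}$.

\medskip\noindent\emph{Sampling.}
Take a prime $P$ between $\max\{L^{d+1},4\ell Q\}$ and twice that number, and regard $\mathcal K_L$ as a subset of $\F_P$. Let $\Omega$ be the set of polynomials over $\F_P$ of degree below $2\ell$. Each $\omega\in\Omega$ defines the assignment $\kappa\mapsto\omega(\kappa)\bmod Q$. On at most $2\ell$ keys, each pattern has at least $(1-Q/P)^{2\ell}\ge1/2$ times its uniform probability. So at least a $p_i/2$ fraction of $\Omega$ satisfies $\mathcal F_i$.

Identify $\Omega$ with the field of order $P^{2\ell}$, and list its elements as $e_1,e_2,\dots$. Let $R_i$ be a power of two with
\[
4(\ell+1)/p_i\le R_i\le8(\ell+1)/p_i .
\]
Then $R_i\le(4\ell Q)^{2\ell}\le|\Omega|$. For uniform $\omega,\omega'\in\Omega$, the points $\omega+e_z\omega'$ with $z\in[R_i]$ are uniform and pairwise independent. By Chebyshev's inequality, none of them satisfies $\mathcal F_i$ with probability at most $2/(R_ip_i)\le1/(2(\ell+1))$.

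Hence a single pair $(\omega,\omega')$ works for all blocks, with suitable indices $z_i\in[R_i]$. Use $\omega+e_{z_i}\omega'$ on the $i$-th interval, and overwrite the heavy keys with their fixed values. The resulting assignment lies in the event.

\medskip\noindent\emph{Counting.}
Enumerate $L$, the heavy keys and their values, the intervals, the pair $(\omega,\omega')$, and all powers of two $R_i\le|\Omega|$ with $\prod_iR_i\le(8(\ell+1))^{\ell+1}/p$. There are $(QH\log n)^{O(\ell)}$ possibilities. For each of them, enumerate the $\prod_iR_i$ tuples $(z_i)$. This list does not depend on the event and has the stated size.
\end{proof}

\section{The Converse Directions}

We combine the element sampling of \cite{DIMV14}, used for a related reverse reduction in \cite{LZ26}, with an encoding of coverage as a 2-CSP. The encoding follows the appendix of \cite{LRSW23} and the reduction from maximum coverage in \cite{KLM24}. We include a proof because we need a search version.

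\begin{lemma}\label{lem:coverage}
Let $\OPT(\Gamma)\le k$ and $\theta\in(0,1/2)$, and let $n=|S|$ exceed a suitable computable function of $k$ and $\theta$. In randomized polynomial time we can construct a 2-CSP with $O(k\log(2k)/\theta)$ variables such that, with probability at least $1/2$:
\begin{itemize}
\item it is satisfiable;
\item every assignment violating at most a $\theta/8$ fraction of its constraints names at most $2k$ sets that leave at most $\theta|U|$ elements uncovered.
\end{itemize}
\end{lemma}
\begin{proof}
Let $b=\lfloor\log n/\log(2k)\rfloor$ and $M=\lceil16(2k+1)\log(2k)/\theta\rceil$. Sample $M$ blocks of $b$ independent uniform elements of $U$.

There are variables $s_1,\dots,s_{2k}$ ranging over $S$. There are also variables $z_1,\dots,z_M$, each ranging over the maps $[b]\to[2k]$ whose fibers have size at most $2b/k$. There are at most $n$ such maps. The constraint on $(s_i,z_j)$ requires $s_i$ to cover all samples of block $j$ that $z_j$ sends to $i$.

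For satisfiability, imagine $k$ copies of each element, so that each sample is a uniform copy. Partition the copies according to a cover of size at most $k$. Cut the parts into at most $2k$ pieces of at most $|U|$ copies each. Let $s_i$ be a set covering piece $i$, and let $z_j$ send each sample to its piece. By the Chernoff bound, some fiber exceeds $2b/k$ with probability at most $2kMe^{-b/(3k)}\le1/4$.

An assignment violating at most a $\theta/8$ fraction of the constraints leaves at most $(\theta/8)(2kM)(2b/k)=\theta Mb/2$ samples uncovered. Now fix $2k$ sets that leave more than $\theta|U|$ elements uncovered. By the Chernoff bound, they leave at most $\theta Mb/2$ samples uncovered with probability at most $e^{-\theta Mb/8}\le n^{-2k-1}$. A union bound over the $n^{2k}$ choices of sets bounds this second failure probability by $1/n\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
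The ``only if'' direction of (a) follows from Theorem~\ref{thm:main}. In (b), Theorem~\ref{thm:search} shows that (i) implies (iii), and (ii) clearly implies (i).

For the other directions, let $G=g(k)$ in (a) and $G=\lceil1/\varepsilon\rceil$ in (b). Put $\theta=3^{-4G}$. In both cases we can find, in randomized FPT time, an assignment violating at most a $\theta/8$ fraction of the constraints of a satisfiable 2-CSP. In (b) this is (iii), since $\theta$ is a constant. In (a) we solve the 2-CSP exactly, using the standard reduction to \kclique{} and self-reducibility.

If $\ln N<4G$, or if $|S|$ is too small for Lemma~\ref{lem:coverage}, solve the instance exactly by brute force. Otherwise, repeatedly apply Lemma~\ref{lem:coverage} to the elements still uncovered, and add the at most $2k$ sets it yields. We can check whether a round shrinks the uncovered part by the factor $\theta$, so $O(\log N)$ attempts per round make all rounds succeed with high probability.

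After at most $1+(\ln N)/(4G)$ rounds nothing is left uncovered. The ratio is at most $2+(\ln N)/(2G)\le(\ln N)/G$.
\end{proof}

\end{document}
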